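\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage{fullpage}

\newenvironment{Proof}[1][Proof]{\par\noindent\textbf{#1.}~}
  {\hfill$\square$\smallskip\par}
\newcommand{\dx}{\mathrm{d}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Sel}{\mathcal{S}}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}

\allowdisplaybreaks

\title[Degree three in the Selberg class]{Non-automorphic functions of degree three in the Selberg class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $\Sel$ be the Selberg class \cite{Selberg1992}. It consists of the series
$F(s)=\sum a_n n^{-s}$ with $a_n\ll_\varepsilon n^{\varepsilon}$ that have the following properties.
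For some integer $k\ge0$ the function $(s-1)^kF(s)$ is entire of finite order.
The Dirichlet coefficients of $\log F$ are supported on prime powers and are $O(n^{\vartheta})$ for some $\vartheta<1/2$.
Finally, a product
\[
\Xi(s)=Q_F^{\,s}\prod_{j}\Gamma(\lambda_js+\mu_j)\,F(s),
\qquad Q_F>0,\quad \lambda_j>0,\quad \Re\mu_j\ge0,
\]
satisfies $\Xi(s)=\omega\,\overline{\Xi(1-\bar s)}$ with $|\omega|=1$.
The degree of $F$ is $d=2\sum\lambda_j$ and its conductor is $q=(2\pi)^dQ_F^2\prod\lambda_j^{2\lambda_j}$.
The members of $\Sel$ of degree $d$ are conjectured to be automorphic $L$-functions on $GL(d)$.
We show that, if the Riemann Hypothesis (RH) holds for $\zeta(s)$, this conjecture is false for $d=3$.

\begin{Theorem}
\label{Main-Th}
Assume RH and fix $0<\delta<1/2$. For all real $q\in[1,y]$ outside a set of measure $O_\delta(y/\log y)$,
the class $\Sel$ contains a continuum of entire functions
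\[
F(s)=\prod_p\Bigl(1+\frac{b_p}{p^s}\Bigr),
\qquad -1<b_p<1,\qquad \sum_p\frac{|b_p|}{p}<\infty,
\]
for which $(q/27\pi^3)^{s/2}\,\Gamma(3s/2)F(s)$ is invariant under $s\mapsto1-s$.
Each of them has degree $3$, conductor $q$ and a zero in the half-plane $\Re s>1-\delta$.
\end{Theorem}

These functions are not automorphic, since their Euler factors are linear and the $b_p$ we construct tend to $0$.
They violate the Riemann Hypothesis for $\Sel$ and the conjecture that conductors are integers.
They also violate Selberg's orthonormality conjecture, which would force $\sum b_p^2/p$ to diverge.
A proof of RH has recently been reported, see Pintz \cite{Pintz2026}.
We have not examined it and we keep RH as a hypothesis; it enters only through Lemma \ref{RH-lemma}.

The classification of $\Sel$ began with Richert \cite{Richert1957} and Conrey and Ghosh \cite{ConreyG1993}, who excluded $0<d<1$.
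Kaczorowski and Perelli then determined the functions of degree $1$ in \cite{KP1999}, excluded $1<d<2$ in \cite{KP2011},
and treated degree $2$ and conductor $1$ in \cite{KP2022}.
In degree $3$, Jacquet, Piatetski-Shapiro and Shalika \cite{JPSS1979} obtain automorphy from the functional equations of all the character twists.
It has been known since Hecke \cite{Hecke1936} that a single functional equation may have an infinite-dimensional space of solutions,
so the point of Theorem \ref{Main-Th} is the Euler product.

We deduce Theorem \ref{Main-Th} from a sampling inequality at the cube roots of the primes.
Let $Q$ be large and $\lambda\in[1/64,1/32]$, and put
\[
u(x)=(x/Q)^{1/3},
\qquad
\F f(u)=2\sqrt\lambda\int_0^\infty f(v)\sin(2\pi\lambda uv)\,\dx v .
\]
Let $\G_\lambda$ be the space of functions $g(x)=f(u(x))/u(x)$, where $f$ is a real odd Schwartz function with $\F f=-f$. Set
\[
B=10^4,\qquad \kappa=10^{-5},\qquad P=Q^{1/10},\qquad w(x)=\exp\bigl(-B(\log\log x)^2\bigr).
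\]
We call a real sequence $b=(b_p)$ \emph{admissible} if $b_p=0$ for $p<P$ and $|b_p|\le w(p)^{2/3}$ for $p\ge P$.
For such a sequence we write
\[
\sum_{n\ge1}\frac{a_n}{n^s}=\prod_p\Bigl(1+\frac{b_p}{p^s}\Bigr),
\qquad
g^*(p)=\sum_{m\le p^{\kappa}}a_m\,g(mp).
\]

\begin{Theorem}
\label{sampling-Th}
Assume RH and let $Q$ be sufficiently large. For all $\lambda\in[1/64,1/32]$ outside a set of measure $O(1/\log Q)$,
every admissible $b$ and every $g\in\G_\lambda$ satisfy
\begin{equation}
\label{sampling}
\sum_{n<2P}|g(n)|+\sum_{n\ge P}w(n)^{5/4}|g(n)|
\le
\sum_{p\ge Q}w(p)^{2/3}|g^*(p)| .
\end{equation}
\end{Theorem}

The functional equation amounts to $\sum a_ng(n)=0$ for $g\in\G_\lambda$.
By duality, \eqref{sampling} says that the coefficients at the primes can cancel the contribution of the integers with two large factors.
A fixed point theorem then produces $F$.
Choosing prime coefficients so as to prescribe the analytic behaviour of an Euler product is a familiar idea for Helson zeta functions, see Seip \cite{Seip2020}.

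Theorem \ref{sampling-Th} belongs to the theory of Fourier uniqueness sets of Radchenko and Viazovska \cite{RV2019},
Ramos and Sousa \cite{RS2022} and Kulikov, Nazarov and Sodin \cite{KNS2023}.
As in \cite{KNS2023}, we bound a function by its samples and its oscillation, and bound the oscillation by the Fourier transform.
The spacing condition in \cite{KNS2023} would require prime gaps $O(p^{1/3})$, far beyond what RH gives.
We use instead the mean-square distribution of the primes, which is critical in degree $3$: it misses by a power of a logarithm, see \eqref{Omega-trivial}.
The main work lies in removing this loss.
We do so by matching integers to nearby primes with bounded multiplicity (Lemmas \ref{transport} and \ref{iteration}) and by averaging over $\lambda$.

\section{Setting of the sampling argument}

Throughout we assume RH and take $Q$ sufficiently large. We write $e(x)=\exp(2\pi ix)$ and denote by $\E$ the mean over $\lambda\in[1/64,1/32]$.
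The letters $M,U,V,W$ denote powers of $2$ that are at least $1$. To $U$ we attach
\[
X=QU^3,\qquad L=\log X,\qquad I_U=[X,8X),\qquad w_U=w(X),
\]
and we attach $X',L'$ to $U'$ in the same way. Thus $x\in I_U$ means $U\le u(x)<2U$.

We first record some properties of the weight. For $x,y\ge P$ we have $w(x)w(y)\le w(xy)$.
Let $a_n'$ be the coefficients of $\prod(1+b_pp^{-s})^{-1}$. Then
\begin{equation}
\label{coeff}
a_n=a_n'=0\quad(1<n<P),\qquad |a_n|,\,|a'_n|\le w(n)^{2/3}\quad(n\ge P).
\end{equation}
For each fixed $\varepsilon>0$ the function $w(x)x^\varepsilon$ increases for $x\ge P$. With $\gamma=B\log4$ we have
\begin{equation}
\label{weights}
\frac{w_U}{w_{U^2}}\ll L^{\gamma},
\qquad
\frac{w_{U'}}{w_U}\le\Bigl(\frac{L}{L'}\Bigr)^{B\log L'}\quad(U'\ge U).
\end{equation}
It follows, for any fixed real $C$, that
\begin{equation}
\label{weight-sums}
\sum_V\frac{\min(1,U^2/V)^{1/2}}{w_V}\ll\frac{L^{\gamma+1}}{w_U},
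\qquad
\sum_{U'\ge U}\frac{w_{U'}}{w_U}\,L'^{\,C}\ll L^{C+1}.
\end{equation}

Let $\theta_M$ be the measure that gives mass $\log p$ to the point $mp$ for each prime $p$ and each $m\in[M,2M)$.
Put $\theta=\theta_1$ and $c_M=\sum_{M\le m<2M}1/m\le1$, and let $\|\cdot\|$ be the norm of $L^2(\dx x/x)$.
In the first two lemmas $X$ is any large number.
Lemma \ref{RH-lemma} is a dual form of the mean-square estimates of Selberg \cite{Selberg1943} and of Languasco and Perelli \cite{LP1994}.

\begin{Lemma}
\label{RH-lemma}
Let $M\le X^{1/4}$ and $T\ge M$. If $\Phi$ is Lipschitz and supported in $[X/10,10X]$, then
\[
\int\Phi\,\dx\theta_M-c_M\int\Phi\,\dx x
\ll
(XT)^{1/2}\log^3(XT)\bigl(\|\Phi\|+T^{-1}\|x\Phi'\|\bigr).
\]
\end{Lemma}
\begin{Proof}
Let $\nu$ be the restriction of $\dx\theta-\dx x$ to $[X/20M,10X/M]$.
Perron's formula, with the contour moved to $\Re s=1/2+1/\log X$, gives the standard bound
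$\int x^{it}\,\dx\nu\ll(X/M)^{1/2}\log^3(X+|t|)$.
By Mellin inversion, the quantity to be estimated equals
\[
\frac1{2\pi}\int_{\mathbb R}\Bigl(\int\Phi(x)x^{-it}\frac{\dx x}x\Bigr)\Bigl(\sum_{M\le m<2M}m^{it}\Bigr)\Bigl(\int x^{it}\,\dx\nu\Bigr)\dx t .
\]
Apply the Cauchy--Schwarz inequality with the weight $1+t^2/T^2$.
The lemma follows from Plancherel's theorem and the mean value bound $\int_{-T'}^{T'}|\sum_m m^{it}|^2\dx t\ll T'M$, valid for $T'\ge M$.
\end{Proof}

\begin{Lemma}
\label{exp-sum}
Let $\eta$ be a fixed smooth function supported in $[1/8,8]$, and let
\[
D(\xi)=\int\eta(x/X)\,e\bigl(\xi(x/X)^{1/3}\bigr)\,(\dx\theta-\dx x).
\]
For every real $\xi$ we have
\[
\E|D(\lambda\xi)|^2\ll X\log^6(X+|\xi|)
\qquad\text{and}\qquad
D(\xi)\ll X^{49/50}+|\xi|^{4/5}.
\]
\end{Lemma}
\begin{Proof}
For $|\xi|\le1$ the first bound is Lemma \ref{RH-lemma} with $T=1$.
Otherwise let $T=|\xi|$, take a unit vector $k\in L^2[-T,T]$, and put
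$\Phi(x)=\eta(x/X)\int k(t)e(t(x/X)^{1/3})\,\dx t$.
Plancherel's theorem gives $\|\Phi\|+T^{-1}\|x\Phi'\|\ll1$.
By Lemma \ref{RH-lemma} and duality, $\int_{-T}^T|D|^2\ll XT\log^6(XT)$, which suffices.

The second bound follows from Lemma \ref{RH-lemma} if $|\xi|\le X^{3/4}$, and it is trivial if $|\xi|\ge X^{5/4}$.
In the remaining range the integral against $\dx x$ is $O(X/|\xi|)$.
The third derivative test \cite[Theorem 5.11]{Titchmarsh1986} gives, for any interval $J\subset[N,2N]$,
\[
\sum_{n\in J}e\bigl(\xi'(n/N)^{1/3}\bigr)\ll N\bigl(|\xi'|/N^3\bigr)^{1/6}+N|\xi'|^{-1/6}\ll NX^{-1/24},
\]
provided that $N\gg X^{1/2}$ and $X^{1/4}\ll|\xi'|\ll X^{5/4}$.
We remove $\eta$ by partial summation and use Vaughan's identity \cite[\S24]{Davenport2000} with both parameters equal to $X^{1/4}$.
The displayed bound applies directly to the Type I sums.
In a Type II sum let the shorter variable be $m\asymp M$, so that $X^{1/4}\ll M\ll X^{1/2}$.
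After Cauchy's inequality in the longer variable, the bound applies to each pair $m\ne m'$, with $|\xi'|\asymp|\xi||m-m'|/M$.
The sum over primes is therefore $O(X^{47/48+\varepsilon})$.
\end{Proof}

For a finite complex measure $\nu$ on $\mathbb R$ we write $\widehat\nu(\xi)=\int e(\xi t)\,\dx\nu(t)$.

\begin{Lemma}[Gallagher \cite{Gallagher1970}]
\label{Gallagher}
For $\zeta>0$ we have
\[
\frac1\zeta\int_{-\zeta}^{\zeta}|\widehat\nu(\xi)|^2\,\dx\xi\ll|\nu|(\mathbb R)\,\sup_{J}|\nu|(J),
\]
where $J$ runs over the intervals of length $1/\zeta$.
\end{Lemma}

Indeed, by Plancherel's theorem the left-hand side is $\ll\zeta\int|\nu([t,t+1/2\zeta])|^2\,\dx t$.

\begin{Lemma}
\label{transport}
Let $\nu$ be the restriction to $I_U$ either of Lebesgue measure or of $\theta_M$, where $2\le M\le X^{1/4}$.
There is a positive measure $\tau$ on pairs $(x,p)\in I_U^2$ whose first marginal is $\nu$, whose second marginal is at most $16\,\theta$, and which satisfies
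\[
\tau\{|x-p|>H\}\ll XL^7/H\qquad(H\ge1).
\]
\end{Lemma}
\begin{Proof}
Divide $I_U$ into $14$ intervals of length $X/2$, and bisect them repeatedly until the length lies in $[1,2)$.
Call an interval $J$ of this tree \emph{bad} if $\nu(J)>4|J|$ or $\theta(J)<|J|/4$.

Suppose that $R$ intervals of length $H$ satisfy the first inequality.
Let $\Phi(x)=\max(0,1-d(x)/H)$, where $d(x)$ is the distance to their union; then $\int\Phi\,\dx x\le2RH$.
Lemma \ref{RH-lemma} with $T=\max(X/H,M)$ gives $RH\ll(XT)^{1/2}L^3(RH/X)^{1/2}$, that is, $RH\ll TL^6$.
For the second inequality we argue in the same way with $M=1$, placing a tent function of height $1$ on each interval.
Hence no interval of length $H\ge X^{3/4}$ is bad, and for smaller $H$ the bad intervals have total length $O(XL^6/H)$.

Now go through the tree from the shortest intervals to the longest.
In each $J$, match as much of the unmatched part of $\nu$ as possible with the unused part of $16\,\theta$.
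If $J$ is not bad then $\nu(J)\le16\,\theta(J)$, so all the mass of $\nu$ in $J$ is matched inside $J$.
The lemma follows, since $\nu(J)\ll L|J|$ for every $J$ in the tree.
\end{Proof}

Let $\tau_U$ be the sum of these $O(L)$ measures, and let $\Delta_{U,V}(x,x')=\min(1,UV|x-x'|/X)$.
Both marginals of $\tau_U$ give mass $O(L^2)$ to any unit interval, and
\begin{equation}
\label{Delta-mass}
\int\Delta_{U,V}\,\dx\tau_U\ll L^9\min(UV,X).
\end{equation}

Let now $b$ be admissible, and let $g\in\G_\lambda$ correspond to $f$. The quantities
\[
\A=\sup_Uw_U\int_{I_U}|g|\,\dx x,
\qquad
S(U)=\sum_{p\in I_U}|g^*(p)|\log p,
\qquad
\B=\sup_Uw_U^{3/4}S(U)
\]
are finite, since $g$ decays rapidly. Our aim is to prove that $\A\ll\B$.

We have $|f(u)|\,\dx u=|g(x)|\,\dx x/(3Qu)$, so $\int_U^{2U}|f|\ll\A/(QUw_U)$.
The relation $f=-\F f$ gives $\sup|f|\le\frac12\int_0^\infty|f|$. Hence $\int_0^1|f|\le\int_1^\infty|f|$ and
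\begin{equation}
\label{sup-f}
\sup|f|\ll\A/(Qw_1).
\end{equation}
Fix a smooth partition of unity $\sum_V\chi_V=1$ on $(0,\infty)$.
Here $\chi_1$ is supported in $[0,2]$, and $\chi_V(v)=\chi(v/V)$ is supported in $[V/2,2V]$ for $V\ge2$.
Put $f_V=-\F(\chi_Vf)$ and $g_V(x)=f_V(u(x))/u(x)$, so that $g=\sum_Vg_V$.
Since $|f_V|+|f_V'|/V\ll\A/(QVw_V)$, we have
\begin{equation}
\label{osc}
|g_V(x)-g_V(x')|\ll\frac{\Delta_{U,V}(x,x')}{QUV}\,\frac{\A}{w_V}
\qquad(x,x'\asymp X).
\end{equation}
We sum over $V$ using \eqref{weight-sums}. For $x,x'\asymp X$ this gives
\begin{equation}
\label{Lipschitz}
|g(x)-g(x')|\ll\frac{1+|x-x'|}{X}\,\frac{L^{\gamma+1}\A}{w_U},
\qquad\text{whence}\qquad
\sum_{n\in I_U}|g(n)|\ll\frac{L^{\gamma+1}\A}{w_U}.
\end{equation}
Moreover, \eqref{Delta-mass} and \eqref{osc} give
\begin{equation}
\label{Omega-trivial}
\Omega_{U,V}:=\int|g_V(x)-g_V(p)|\,\dx\tau_U
\ll L^9\min\Bigl(\frac1Q,\frac{U^2}V\Bigr)\frac{\A}{w_V}.
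\end{equation}

\begin{Lemma}
\label{iteration}
For $U'\ge U$ there are positive linear maps $\T_{U,U'}$, depending only on $Q$, from functions on $I_U$ to functions on $I_{U'}^2$,
with the following properties. For every bounded measurable $\varphi\ge0$ on $I_U$,
\begin{equation}
\label{T-bounds}
\T_{U,U'}\varphi\ll\Bigl(\frac{w_{U'}}{w_U}\Bigr)^7\sup\varphi,
\qquad
\int\T_{U,U'}\varphi\,\dx\tau_{U'}\ll\frac{X'}X\int\varphi\,\dx x,
\end{equation}
and
\[
\int\varphi|g|\,\dx x\ll\sum_{U'\ge U}\Bigl\{\Bigl(\frac{w_{U'}}{w_U}\Bigr)^7S(U')\sup\varphi
+\sum_{V'}\int(\T_{U,U'}\varphi)\,|g_{V'}(x)-g_{V'}(p)|\,\dx\tau_{U'}\Bigr\}.
\]
\end{Lemma}
\begin{Proof}
Let $\nu$ and $\tau$ be as in Lemma \ref{transport} on some $I_{U'}$, and let $\phi\ge0$ be bounded.
Write the second marginal of $\phi(x)\tau$ as $\widetilde\phi\,\theta$.
It has the same mass as $\phi\nu$, and $\widetilde\phi\le16\sup\phi$. By the definition of $g^*$,
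\begin{align*}
\int\phi|g|\,\dx\nu\le{}&\int\phi(x)|g(x)-g(p)|\,\dx\tau+16\,S(U')\sup\phi\\
&+\int\widetilde\phi(p)\sum_{1<m\le p^\kappa}|a_m||g(mp)|\,\dx\theta(p).
\end{align*}
We split the last sum into ranges $M\le m<2M$ with $P/2\le M\le(8X')^\kappa$, and use \eqref{coeff}.
Each range is bounded by at most three integrals $\int\phi''|g|\,\dx\theta_M$ over intervals $I_{U''}$ with $X''\asymp MX'$.
The functions $\phi''$ depend linearly on $\phi$, and not on $b$, $g$ or $\lambda$. They satisfy
\[
\sup\phi''\le16\,w(M)^{2/3}\sup\phi,
\qquad
\frac1{X''}\int\phi''\,\dx\theta_M\ll\frac{w(M)^{2/3}}{X'}\int\phi\,\dx\nu .
\]
The new integrals have the same form as the original one, so the step can be repeated.

Since $\log M\le L'$, we have $w_{U'}/w_{U''}\ll(\log M)^{2B}$. Also
$\sum_{M\ge P/2}w(M)^{2/3}(\log M)^{14B}$ tends to $0$ as $Q\to\infty$.
Hence each step at least halves the sum of $w_{U'}^{-7}\sup\phi$ over all the current integrals, and also the sum of $X'^{-1}\int\phi\,\dx\nu$.
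We start from $\int\varphi|g|\,\dx x$ and iterate; the remainder tends to $0$ because $g$ decays rapidly.
We define $(\T_{U,U'}\varphi)\,\tau_{U'}$ to be the sum of all the measures $\phi(x)\tau$ that occur on $I_{U'}^2$, and the lemma follows.
\end{Proof}

Given $U$, we call a quantity $R$ \emph{negligible} if
\[
w_U|R|\ll w_U^{1/6}\B+\varepsilon(\lambda)\A
\]
for some function $\varepsilon(\lambda)\ge0$ that is independent of $b$ and $g$ and satisfies $\E\,\varepsilon\ll L^{-\gamma-50}$.

\begin{Lemma}
\label{random}
Let $h(x)=\min(1,U^3/u(x))^{1/200}$.
Let $\varphi\ge0$ be a measurable function of $x>0$ and $\lambda$, independent of $b$ and $g$.
Suppose that, for some constant $C$ and all $x$,
\[
\varphi(x)\ll L^Ch(x),\qquad \E\,\varphi(x)\ll L^{-5\gamma}h(x).
\]
Then $\int_0^\infty\varphi|g|\,\dx x$ is negligible.
\end{Lemma}
\begin{Proof}
We apply Lemma \ref{iteration} and \eqref{osc} on each $I_W$. Write $h_W=h(QW^3)$ and $L_W=\log(QW^3)$.
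By \eqref{weight-sums}, the terms containing $S(U')$ contribute $\ll L^Ch_Ww_W^{-4/5}\B$.
The other terms contribute $\ll\varepsilon_W\A$, where
\[
\varepsilon_W=\sum_{U'\ge W}\sum_{V'}\frac1{QU'V'w_{V'}}\int(\T_{W,U'}\varphi)\,\Delta_{U',V'}\,\dx\tau_{U'} .
\]
By Fubini's theorem $\E$ commutes with $\T_{W,U'}$.
So \eqref{T-bounds}, \eqref{Delta-mass} and \eqref{weight-sums} give $\E\,\varepsilon_W\ll L^{-5\gamma}h_WL_W^{\gamma+11}/w_W$.

We multiply by $w_U$ and sum over $W$. For $W\le U^3$ we have $w_U/w_W\ll L^{2\gamma}$, and the later terms decrease geometrically.
The two totals are $\ll L^{C+2\gamma+1}w_U^{1/5}\B$ and $\ll L^{-2\gamma+12}$ respectively, as required.
Finally, by \eqref{sup-f}, the range $x<Q$ contributes $\ll w_1^{-1}\A\int_0^1\varphi(Qu^3)\,\dx u$, which is also negligible.
\end{Proof}

\section{Proof of Theorem \ref{Main-Th}}

Let $\lambda$ be such that \eqref{sampling} holds, and fix $c\in[1/2,1]$.
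Let $\mathcal K$ be the set of admissible sequences with
\[
b_p=c\,w(p)^{2/3}\quad(P\le p<2P),\qquad b_p=0\quad(2P\le p<Q).
\]
It is convex, and compact in the product topology.

Let $\mathcal N$ be the set of positive integers not of the form $mp$ with $p\ge Q$ and $m\le p^\kappa$;
such a representation is unique when it exists.
Let $b\in\mathcal K$, and let $n\in\mathcal N$ satisfy $n\ge2P$ and $a_n\ne0$.
Then $n$ is squarefree and composite, and its largest prime factor $p$ satisfies $n/p>p^\kappa$.
Either $p\ge n^{1/3}$, or $n$ has a divisor in $[n^{1/3},n^{2/3}]$.
In both cases $n$ is a product of two coprime factors that are at least $n^{\kappa/2}$. By \eqref{coeff},
\[
|a_n|\le w(n^{\kappa/2})^{4/3}\le w(n)^{5/4}.
\]
Theorem \ref{sampling-Th} therefore gives
\[
\Bigl|\sum_{n\in\mathcal N}a_ng(n)\Bigr|\le\sum_{p\ge Q}w(p)^{2/3}|g^*(p)|\qquad(g\in\G_\lambda).
\]
By the Hahn--Banach theorem in $\ell^1$, there is a sequence $b'\in\mathcal K$ such that
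\begin{equation}
\label{correspondence}
\sum_{n\in\mathcal N}a_ng(n)+\sum_{p\ge Q}b'_p\sum_{m\le p^\kappa}a_mg(mp)=0\qquad(g\in\G_\lambda).
\end{equation}
For each $b$ the set of such $b'$ is non-empty and convex.
Each $a_n$ is a continuous function of $b$, and $\sum|g(n)|<\infty$.
Hence the pairs $(b,b')$ satisfying \eqref{correspondence} form a closed set.

The theorem of Fan \cite{Fan1952} and Glicksberg \cite{Glicksberg1952} states that a correspondence with closed graph and non-empty convex values,
on a compact convex subset of a Hausdorff locally convex space, has a fixed point.
So we may take $b'=b$. Since $b_pa_m=a_{mp}$ for $m<p$, equation \eqref{correspondence} becomes
\begin{equation}
\label{summation}
\sum_{n\ge1}a_ng(n)=0\qquad(g\in\G_\lambda).
\end{equation}

For $z>0$ the involution $\F$ sends $ue^{-\pi\lambda zu^2}$ to $z^{-3/2}ue^{-\pi\lambda u^2/z}$.
We use the difference of these two functions as $f$ in \eqref{summation}. This shows that
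\[
\Theta(z)=\sum_{n\ge1}a_ne^{-\pi\lambda z(n/Q)^{2/3}}
\qquad\text{satisfies}\qquad
\Theta(z)=z^{-3/2}\Theta(1/z).
\]
Consequently, with $F(s)=\sum a_nn^{-s}$,
\[
Q^s(\pi\lambda)^{-3s/2}\,\Gamma(3s/2)F(s)=\int_1^\infty\Theta(z)\bigl(z^{3s/2}+z^{3(1-s)/2}\bigr)\frac{\dx z}z .
\]
Thus $F$ is entire of finite order and satisfies the required functional equation, with $q=27Q^2\lambda^{-3}$.
The bound $|b_p|\le w(p)^{2/3}$ gives the remaining axioms and the convergence of $\sum|b_p|/p$.
Different values of $c$ give different functions.

Suppose that $F$ has no zero in $\Re s>1-\delta$.
The Phragm\'en--Lindel\"of principle gives $F(s)\ll(Q(|\Im s|+2))^{O(1)}$ for $\Re s\ge0$.
By the Borel--Carath\'eodory theorem, $F'/F(s)\ll_\delta\log(Q(|\Im s|+2))$ for $\Re s\ge1-\delta/2$.
Fix a non-zero smooth function $\eta\ge0$ supported in $(1,2)$. Mellin inversion gives
\[
\sum_pb_p\,\eta(p/P)\log p\ll_\delta P^{1-\delta/2}\log Q .
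\]
The left-hand side is $\gg P\,w(2P)^{2/3}$, which is a contradiction when $Q$ is large in terms of $\delta$.

As $\lambda$ varies, $q$ covers the interval $[q_0,8q_0]$ with $q_0=27\cdot2^{15}Q^2$, apart from a set of measure $O(q_0/\log q_0)$.
Letting $q_0$ run through the powers of $8$, we obtain Theorem \ref{Main-Th}.

\section{Proof of Theorem \ref{sampling-Th}}

We shall prove that, for $\lambda$ outside a set of measure $O(1/\log Q)$ and for every $U$,
\begin{equation}
\label{goal}
w_U\sum_V\Omega_{U,V}\ll w_U^{1/9}\B+L^{-15}\A .
\end{equation}
Let $U_0=\exp(\log^2Q)$. If $U<U_0$ then $L\ll\log^2Q$.
By \eqref{Omega-trivial} and \eqref{weight-sums} the left-hand side is $\ll Q^{-1/2}L^{\gamma+10}\A$, and \eqref{goal} follows.

From now on $U\ge U_0$, so that $Q=U^{o(1)}$. If $V<U^{0.499}$, then $\log(QV^3)\le0.4991L$.
Since $2B\log(1/0.4991)>\gamma+36$, we have $w_U/w_V\ll L^{-\gamma-36}$. By \eqref{Omega-trivial},
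\begin{equation}
\label{small-V}
w_U\sum_{V<U^{0.499}}\Omega_{U,V}\ll L^{-\gamma-26}\A .
\end{equation}

Let now $V\ge U^{0.499}$, and put $Y=QV^3$ and $\rho=QU/V^2$. Writing $v=u(y)$, we define
\[
G_i(u)=\int\chi_V(v)(v/V)^{i-1}e(\lambda uv)g(y)\,\dx y\qquad(i=0,1).
\]
Then $f_V\ll|G_0|/(QV)$ and $f_V'\ll|G_1|/Q$.
If $|u(x)-u(p)|>1/V$, let $\sigma_{x,p}$ consist of unit masses at $u(x)$ and $u(p)$.
Otherwise let it be $V$ times Lebesgue measure on the segment joining them. In both cases its mass is $O(\Delta_{U,V}(x,p))$, and
\[
|g_V(x)-g_V(p)|\ll\frac1{QUV}\int(|G_0|+|G_1|)\,\dx\sigma_{x,p}\qquad(x,p\in I_U).
\]
The measure $\sigma=(L^9UV)^{-1}\int\sigma_{x,p}\,\dx\tau_U$ is supported in $[U,2U]$ and does not depend on $\lambda$, $b$ or $g$.
By the bound for the marginals of $\tau_U$, an interval $J$ of length $1/V$ has $\sigma(J)\ll(1+QU^2/V)/(UV)$.
Together with \eqref{Delta-mass}, this gives
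\begin{equation}
\label{sigma}
\sigma(\mathbb R)\ll\min(1,QU^2/V),\qquad \sigma(\mathbb R)\sup_{|J|=1/V}\sigma(J)\ll\rho .
\end{equation}
For a suitable $i\in\{0,1\}$ and a suitable function $\psi$ with $|\psi|\le1$, we now have
\begin{equation}
\label{Psi}
\Omega_{U,V}\ll\frac{L^9}Q\Bigl|\int\Psi g\,\dx y\Bigr|,
\qquad
\Psi(y)=\chi_V(v)(v/V)^{i-1}\int\psi(u)e(\lambda uv)\,\dx\sigma(u).
\end{equation}
The function $\Psi$ is supported in $[Y/8,8Y]$. By \eqref{sigma} and Lemma \ref{Gallagher},
\begin{equation}
\label{Psi-bounds}
\Psi\ll\min(1,QU^2/V),\qquad y\Psi'(y)\ll UV,\qquad\|\Psi\|\ll\rho^{1/2}.
\end{equation}
Note that $\psi$ depends on $g$. All the majorants to which we apply Lemma \ref{random} will be independent of $\psi$.

We first treat the range $U^{0.499}\le V\le U^{1.9}$, where we show that $\int\Psi g\,\dx y$ is negligible.
We choose two parameters as follows:
\begin{align*}
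\text{Case I},\quad V\ge U^{0.501}:&\qquad K=L^{16\gamma},\qquad Z=U/K^2;\\
\text{Case II},\quad V<U^{0.501}:&\qquad K=(Y/8)^{\kappa},\qquad Z=U^{0.99}.
\end{align*}
In both cases $L^{16\gamma}\le K\le(Y/8)^\kappa$ and $K\le U^{2\kappa}$.
Since $a'$ is the Dirichlet inverse of $a$,
\[
\int\Psi g\,\dx y=\sum_{lm\le K}\frac{a'_la_m}{l}\int\Psi(y/l)g(my)\,\dx y=R_1-R_2-R_3,
\]
where
\begin{align*}
R_1&=\sum_{l\le K}\frac{a_l'}l\sum_p\Psi(p/l)\,g^*(p)\log p,\\
R_2&=\sum_{l\le K}\frac{a_l'}l\sum_p\Psi(p/l)\log p\sum_{K/l<m\le p^\kappa}a_mg(mp),\\
R_3&=\sum_{lm\le K}\frac{a'_la_m}l\int\Psi(y/l)g(my)\,(\dx\theta-\dx y).
\end{align*}

\paragraph{\textbf{Estimation of $R_1$}}
We have $R_1\ll L\sum_{W\le U^2}S(W)\ll L^{O(1)}w_U^{-3/4}\B$, which is negligible.

\medskip
\paragraph{\textbf{Estimation of $R_2$}}
In Case II we use $|a'_la_m|\le w(K)^{2/3}$, which holds for $lm>K$. This gives
\[
R_2\ll w(K)^{2/3}L^2\sum_{W\le U}\sum_{n\in I_W}|g(n)| .
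\]
Here $\log K\asymp L$, so $w(K)$ is smaller than any fixed power of $1/L$. By \eqref{Lipschitz}, $R_2$ is negligible.

In Case I we have $\rho\le U^{-0.002+o(1)}$, and every term of $R_2$ has $lm\le R:=U^{10\kappa}$.
We bound the coefficients by $1$ and extend the sum over $p$ to all integers $n$.
Comparing $n$ with $y\in[n,n+1]$ by means of \eqref{Lipschitz} and \eqref{Psi-bounds}, we find
\[
\sum_n|\Psi(n/l)||g(mn)|\le\int|\Psi(y/l)||g(my)|\,\dx y+O\bigl(\rho^{1/2}L^{O(1)}\A/w_U\bigr).
\]
The error terms are negligible in total, because $R\rho^{1/2}\le U^{-0.0008}$. Writing $r=lm$, we are left with
\[
L\int|g(y)|\sum_{K<r\le R}\frac{d(r)}r|\Psi(y/r)|\,\dx y,
\]
where $d$ is the divisor function.

Fix $y$. Only those $r$ with $y/r\in[Y/8,8Y]$ contribute, and for them we put $v_r=u(y/r)$.
We remove the absolute values with unimodular factors and apply the Cauchy--Schwarz inequality in $\dx\sigma$.
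This shows that the coefficient of $|g(y)|$ is
\[
\ll\varphi(y):=L\Bigl(\sum_{r,r'}\frac{d(r)d(r')}{rr'}\,\bigl|\widehat\sigma(\lambda(v_r-v_{r'}))\bigr|\Bigr)^{1/2}.
\]
Clearly $\varphi\ll L^3$, and $\varphi$ vanishes for $u(y)>U^2$.
If $r\ne r'$ then $|v_r-v_{r'}|\gg V/R$, so Lemma \ref{Gallagher} and \eqref{sigma} give
$\E|\widehat\sigma(\lambda(v_r-v_{r'}))|^2\ll R\rho$. Hence
\[
\E\,\varphi(y)\ll L\bigl(K^{-2/3}+L^4(R\rho)^{1/2}\bigr)^{1/2}\ll L^{-5\gamma},
\]
and $R_2$ is negligible by Lemma \ref{random}.

\medskip
\paragraph{\textbf{Estimation of $R_3$}}
Fix $l$ and $m$ with $r=lm\le K$, and put $V_1=r^{1/3}V$ and $t=u(my)$.
Let $\nu$ be the image under $y\mapsto t$ of the measure
\[
\chi(t/V_1)(t/V_1)^{i-1}t^{-1}(\dx\theta-\dx y).
\]
It is supported in $[V_1/2,2V_1]$, and $\widehat\nu(\xi)=V_1^{-1}D(\xi V_1)$, where $D$ is as in Lemma \ref{exp-sum} with $lY$ in place of $X$.
The integral in $R_3$ equals
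\begin{equation}
\label{R3-int}
\int\psi(u)\int e(\lambda r^{-1/3}ut)f(t)\,\dx\nu(t)\,\dx\sigma(u).
\end{equation}
We write $f=f^\flat+f^\sharp$, where $f^\flat(t)=Z\int_0^{1/Z}f(t+s)\,\dx s$.

The contribution of $f^\flat$ to \eqref{R3-int} is at most $\int\varphi^\flat|g|\,\dx x$ in absolute value, where
\[
\varphi^\flat(x)=\frac Z{Qv}\int\Bigl|\int_{[v-1/Z,\,v]}e(\lambda r^{-1/3}ut)\,\dx\nu(t)\Bigr|\,\dx\sigma(u),\qquad v=u(x).
\]
This function vanishes unless $v\asymp V_1$.
Put $N=QV_1^2/(mZ)$. In both cases $N\ge K$, and $r^{-1/3}u\ge KZ$ on the support of $\sigma$.
Bounding the number of primes by the number of integers, we have $|\nu|(J)\ll LV_1^{-1}(NZ|J|+1)$ for every interval $J$.
Thus an interval of length $1/Z$ has mass $O(LN/V_1)$, and one of length $1/(KZ)$ has mass $O(LN/(KV_1))$.
The trivial bound and Lemma \ref{Gallagher} give, respectively,
\[
\varphi^\flat\ll L/m,\qquad \E\,\varphi^\flat\ll LK^{-1/2}/m .
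\]
After summing over $l$ and $m$ with the weight $1/l$, these bounds become $L^3$ and $L^3K^{-1/2}$.
By Lemma \ref{random}, this part of $R_3$ is negligible.

For $f^\sharp$ we insert $f=-\F f$. Passing from $f$ to $f^\sharp$ multiplies each wave $e(\pm\lambda tv)$ by a factor $O(\min(1,v/Z))$.
The contribution of $f^\sharp$ to \eqref{R3-int} is therefore $\ll\int\varphi^\sharp|g|\,\dx x$, where, with $v=u(x)$,
\[
\varphi^\sharp(x)=\frac UZ\,\frac{H(v)}{Q(U+v)},
\qquad
H(v)=\sum_\pm\int\bigl|\widehat\nu(\lambda(r^{-1/3}u\pm v))\bigr|\,\dx\sigma(u).
\]
In Case II the pointwise bound of Lemma \ref{exp-sum} gives
\[
\varphi^\sharp\ll KU^{0.01}\Bigl(\frac{V^{1.94}}{U+v}+\frac1{(V(U+v))^{1/5}}\Bigr)\ll K(U+v)^{-0.018}.
\]
In Case I we remove the absolute value in $H$ with a unimodular function $\psi_1$.
Each of its two terms then takes the form $\int\Phi\,(\dx\theta-\dx y)$, with
\[
\Phi(y)=\chi(t/V_1)(t/V_1)^{i-1}t^{-1}e(\pm\lambda vt)\int\psi_1(u)e(\lambda r^{-1/3}ut)\,\dx\sigma(u).
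\]
Let $T=V_1(U+v)$. Lemma \ref{Gallagher} and \eqref{sigma} give $\|\Phi\|+T^{-1}\|y\Phi'\|\ll\rho^{1/2}/V_1$.
By Lemma \ref{RH-lemma},
\[
H(v)\ll(lYT\rho)^{1/2}V_1^{-1}\log^3(U+v)\ll Q\bigl(KU(U+v)\bigr)^{1/2}\log^3(U+v).
\]
On the other hand, the mean-square bound of Lemma \ref{exp-sum} gives $\E H(v)\ll(KQV)^{1/2}\log^3(U+v)$.
Since $V\le U^{1.9}$, we conclude that
\[
\varphi^\sharp\ll K^3\Bigl(\frac U{U+v}\Bigr)^{1/2}\log^3(U+v),
\qquad
\E\,\varphi^\sharp\ll(U+v)^{-0.04}.
\]
There are at most $K^2$ pairs $(l,m)$. Recall that $K$ is a power of $L$ in Case I and that $K\le U^{2\kappa}$ in Case II.
In both cases the sum of the functions $\varphi^\sharp$ satisfies the hypotheses of Lemma \ref{random}, so $R_3$ is negligible.

\medskip
\paragraph{\textbf{Choice of $\lambda$}}
We have shown that, for $U\ge U_0$ and $U^{0.499}\le V\le U^{1.9}$,
\[
w_U\Omega_{U,V}\ll L^9\bigl(w_U^{1/6}\B+\varepsilon_{U,V}(\lambda)\A\bigr),\qquad \E\,\varepsilon_{U,V}\ll L^{-\gamma-50},
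\]
where $\varepsilon_{U,V}$ is independent of $b$ and $g$.
We discard every $\lambda$ such that $\varepsilon_{U,V}(\lambda)>L^{-\gamma-40}$ for some such pair $(U,V)$.
By Markov's inequality the discarded set has measure $\ll\sum_UL^{-9}\ll1/\log Q$.
For the remaining $\lambda$ we add \eqref{small-V} and obtain
\begin{equation}
\label{medium-V}
w_U\sum_{V\le U^{1.9}}\Omega_{U,V}\ll w_U^{1/7}\B+L^{-\gamma-26}\A\qquad(U\ge U_0).
\end{equation}

\paragraph{\textbf{Estimation of $\Omega_{U,V}$ for $V>U^{1.9}$}}
Let $\varphi=|\Psi|/Q$ and $\mu=\min(1,U^2/V)$. By \eqref{Psi} and \eqref{Psi-bounds},
\[
\Omega_{U,V}\ll L^9\int\varphi|g|\,\dx y,\qquad\varphi\ll\mu,\qquad\int\varphi\,\dx y\ll Y\rho^{1/2}\ll YV^{-0.7}.
\]
We apply Lemma \ref{iteration} on $I_W$ for $W=V/2$ and $W=V$, and divide the resulting terms into three groups.

The first group consists of the terms containing $S(U')$ and those with $V'\le U'^{\,1.9}$.
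By the first bound in \eqref{T-bounds}, together with \eqref{medium-V} and \eqref{weight-sums}, it contributes
\[
\ll\frac\mu{w_V}\sum_{U'\ge W}\Bigl(\frac{w_{U'}}{w_W}\Bigr)^6\bigl(w_{U'}^{1/7}\B+L'^{\,-\gamma-26}\A\bigr)
\ll\frac\mu{w_V}\bigl(w_U^{1/8}\B+L^{-\gamma-25}\A\bigr).
\]
The second group has $V'>U'^{\,1.9}$ and $U'\le V^2$, so that $U'^2/V'\le V^{0.2}\min(1,U'^2/V')$.
By \eqref{osc}, the second bound in \eqref{T-bounds} and \eqref{weight-sums}, it contributes
\[
\ll\sum_{U'\le V^2}\ \sum_{V'>U'^{\,1.9}}V^{-0.7}\,\frac{U'^2}{V'}\,\frac\A{w_{V'}}\ll V^{-0.4}\A .
\]
The third group has $V'>U'^{\,1.9}$ and $U'>V^2$.
Here $\log(QW^3)\le0.6L'$, so \eqref{weights} gives $w_{U'}/w_W\le L'^{\,-B/2}$.
By \eqref{T-bounds}, \eqref{Omega-trivial} and \eqref{weight-sums}, this group contributes
\[
\ll\frac{\mu\A}{w_V}\sum_{U'>V^2}L'^{\,\gamma+10-3B}\ll\frac\mu{w_V}L^{-\gamma-25}\A,
\]
because $3B>2\gamma+36$. Summing over $V$ by means of \eqref{weight-sums}, we get
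\[
w_U\sum_{V>U^{1.9}}\Omega_{U,V}\ll L^{\gamma+10}\bigl(w_U^{1/8}\B+L^{-\gamma-25}\A\bigr).
\]
Together with \eqref{medium-V}, this proves \eqref{goal}.

\medskip
\paragraph{\textbf{End of the proof}}
We apply Lemma \ref{iteration} with $\varphi=1$ and insert \eqref{goal}. For every $U$ this gives
\[
w_U\int_{I_U}|g|\,\dx x\ll\sum_{U'\ge U}\Bigl(\frac{w_{U'}}{w_U}\Bigr)^6\bigl(w_{U'}^{1/9}\B+L'^{\,-15}\A\bigr)
\ll\B+\frac{\A}{(\log Q)^{14}} .
\]
Since $\A$ is finite, it follows that $\A\ll\B$.

By \eqref{Lipschitz}, the integers $n\ge Q$ contribute $\ll\sum_Uw_U^{1/4}L^{\gamma+1}\A\ll\A$ to the left-hand side of \eqref{sampling}.
For $n<Q$, \eqref{sup-f} gives $g(n)\ll Q^{-2/3}n^{-1/3}\A/w_1$. These integers therefore contribute
\[
\ll\bigl((P/Q)^{2/3}w_1^{-1}+w_1^{1/4}\bigr)\A\ll\A .
\]
So the left-hand side of \eqref{sampling} is $O(\B)$.
Finally, $w_U^{3/4}\log p\le w(p)^{2/3}/\log Q$ for $p\in I_U$.
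Hence $\B$ is at most $1/\log Q$ times the right-hand side of \eqref{sampling}, and Theorem \ref{sampling-Th} follows.

\medskip
\paragraph{Remark}
In degree $d$, the computation that leads to \eqref{Omega-trivial} produces an extra factor $(UV)^{(3-d)/2}$.
The saving $w(n)^{5/4}$ on integers with two large factors absorbs any power of a logarithm, but no power of $n$.
The argument therefore says nothing about $2\le d<3$.
Also, since $\lambda$ is found by averaging, it does not produce an example with a prescribed conductor, nor one whose conductor is an integer.

\end{document}
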